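\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem \ref{main}}
\newtheorem*{thmB}{Theorem \ref{pont}}
\newtheorem*{thmC}{Theorem \ref{euler}}
\newtheorem*{corA}{Corollary \ref{smooth}}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cp}{\mathbb{CP}}
\newcommand{\rp}{\mathbb{RP}}
\newcommand{\EE}{\mathcal{E}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Eu}{Eu}

\title{Zoll convex bodies and the Hopf flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A smooth, strongly convex body in $\C^n$ is Zoll if all characteristics on its boundary are closed and have the same minimal period. We prove that the characteristic flow of such a body is topologically conjugate to the Hopf flow for every $n$, and smoothly conjugate to it for $n\leq 4$. The main step determines the Pontryagin classes of the orbit space. For this, we lift the inclusion of the threefold iterated loops to a morphism of spectral sequences. On the first page it is a Gysin morphism, given by an Euler class, while on the abutment it does not depend on the body. A $3$--adic limit extracts the characteristic classes from this comparison.
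\end{abstract}

\section{Introduction}
Let $n\geq 2$ and let $Y\subset\C^n$ be the boundary of a compact convex body containing the origin in its interior. We always assume that $Y$ is smooth and has positive definite second fundamental form. The standard Liouville form restricts to a contact form on $Y$. Its Reeb flow $\varphi_t$ is the \textit{characteristic flow}. One calls $Y$ \textit{Zoll} if all orbits are closed and have the same minimal period, which we scale to be $1$. The model is the round sphere with the Hopf flow $z\mapsto e^{2\pi it}z$. Zoll hypersurfaces are the local maximizers of the systolic ratio \cite{AB}, and a basic question about them is whether their flows can differ from the model.

This is already a problem about circle actions. The orbit space $B$ of a Zoll flow is a symplectic manifold \cite{BW} homotopy equivalent to $\cp^{n-1}$. For every $n\geq4$ there are infinitely many pairwise non-homeomorphic smooth manifolds in this homotopy type, and each is the orbit space of a free circle action on a homotopy sphere \cite{MY,Hs}. We show that convex bodies realize only the standard homeomorphism type.

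\begin{thmA}
Let $Y\subset\C^n$ be a Zoll convex hypersurface. Then there is a homeomorphism $g\colon Y\to S^{2n-1}$ with $g(\varphi_t(x))=e^{2\pi it}g(x)$ for all $x$ and $t$. In particular, $B$ is homeomorphic to $\cp^{n-1}$.
\end{thmA}

\begin{corA}
For $n\leq4$, one can choose $g$ to be a diffeomorphism. For each $n$, the characteristic flows of Zoll convex hypersurfaces in $\C^n$ fall into finitely many smooth conjugacy classes.
\end{corA}

Most of the work goes into the following statement, where $e\in H^2(B;\Z)$ is the Euler class of $Y\to B$.

\begin{thmB}
The total Pontryagin class of $B$ is $(1+e^2)^n$.
\end{thmB}

Our method resembles a construction of Meier \cite{Me} from string topology. He lifts Gysin maps between loop spaces to morphisms of spectral sequences, where they can be identified with finite-dimensional Gysin maps on an early page. He uses the Serre filtration and passes from that page to the abutment. We use the filtration of the loop space of $\C^n$ by the dual action, and we argue in the opposite direction. The inclusion of the threefold iterated loops induces a map that is known on the abutment, and so we learn the Gysin map on the first page. The outcome is a formula for the negative bundle $\nu_k$ of the manifold $C_k$ of $k$--fold iterated orbits. Here $u$ generates the cohomology of $BS^1$.

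\begin{thmC}
Let $k$ be divisible by $3$, and let $\mu_k$ be the complement in $\nu_k$ of the subbundle fixed by $\Z/3$. Then its equivariant Euler class is
\[\Eu(\mu_k)=\pm\prod_{0<j<k,\ 3\nmid j}(ju)^n\quad\text{in}\quad H^*_{S^1}(C_k;\Z)=\Z[u]/(k^nu^n).\]
\end{thmC}

This is an identity between torsion classes. For $k=3^r$ it gives congruences for the Chern classes of $B$, and these become equalities as $r\to\infty$.

\medskip
The low-dimensional cases were known before. On $S^3$, every Zoll contact form is standard up to scale \cite{ABHS}. For $n=3$, the orbit space can be identified by the theory of symplectic four-manifolds \cite{OO}. Zoll forms close to the standard one are standard up to scale in all dimensions; see \cite{AB}. For arbitrary $n$, Ginzburg, G\"urel and Mazzucchelli \cite{GGM} characterize Zoll convex hypersurfaces by their spectral invariants. The work closest to ours is that of Mazzucchelli and Radeschi \cite{MR}. They use equivariant Morse theory of the dual action to show that a convex hypersurface with periodic flow resembles an ellipsoid in its spectral invariants and in the homology of its strata. In the Zoll case such homological information cannot distinguish $B$ from $\cp^{n-1}$. To our knowledge, the homeomorphism type of $B$ was open for every $n\geq4$.

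Several ingredients are borrowed. The variational principle is Clarke's \cite{Cl}, and we reduce it to finite dimensions as in \cite{EH,AK}. The splitting of the index form of an iterate goes back to Bott \cite{Bo}. The absence of conjugate points on minimizers is part of Ekeland's index theory \cite{Ek}. Finally, products of equivariant Euler classes over Fourier modes are known to give Gamma classes \cite{Ir}. The product in Theorem \ref{euler} is a truncation of the $p$--adic version, which appears for quantum connections in \cite{BPS}. We use no result from these last two papers.

We do not obtain a smooth conjugacy for $n\geq5$, and we do not show that $g$ can be chosen to preserve the contact forms.

\medskip
Section 2 fixes notation and collects what we need from surgery theory. In Section 3, we set up the dual action functional and determine its negative bundles. Section 4 constructs the morphism of spectral sequences and proves Theorem \ref{euler}. In Section 5, we deduce Theorem \ref{pont}, linearize the flow at half its period, and prove Theorem \ref{main}.

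\section{Preliminaries}
\subsection{The flow and its orbit space}
We regard $\C^n$ as a real Euclidean space and write $J$ for its complex structure. Let $H\colon\C^n\to[0,\infty)$ be positively homogeneous of degree $2$ with $H^{-1}(1)=Y$. It is smooth away from $0$, and there is a constant $c\geq1$ with
\[c^{-1}\leq H''(z)\leq c\qquad(z\neq0).\]
The flow of $\dot z=J\nabla H(z)$ is homogeneous of degree $1$ and restricts to $\varphi_t$ on $Y$. We denote it by $\varphi_t$ as well. From now on $Y$ is Zoll, so that $\T=\R/\Z$ acts freely on $\C^n\setminus\{0\}$.

Cohomology has integer coefficients unless stated otherwise, and $H^*_\T$ is Borel cohomology. Let $\C_j$ be the character of weight $j$ and put $u=c_1(\C_1)\in H^2_\T(pt)$. We identify equivariant vector bundles on $Y$ with vector bundles on $B=Y/\T$. Let $L$ correspond to $Y\times\C_1$ and put $e=c_1(L)$. The manifold $B$ is simply connected, and the Gysin sequence gives $H^*(B)=\Z[e]/(e^n)$. Hence $e$ determines a homotopy equivalence
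\[h\colon B\to\cp^{n-1}\]
that is covered by an equivariant map $Y\to S^{2n-1}$.

Write $Y_{(k)}$ for $Y$ with $s\in\T$ acting by $\varphi_{ks}$.

\begin{lemma}\label{Yk}
We have $H^*_\T(Y_{(k)})=\Z[u]/(k^nu^n)$, and the projection to $B$ pulls $e$ back to $ku$.
\end{lemma}
\begin{proof}
The Borel construction of $Y_{(k)}$ is a circle bundle over $B\times B\T$ with Euler class $\pm(e-ku)$. This class is not a zero divisor in $\Z[e,u]/(e^n)$, so the Gysin sequence gives the claim.
\end{proof}

\subsection{Homotopy projective spaces}\label{surgery}
Let $m\geq3$ and let $h\colon N\to\cp^m$ be a homotopy equivalence from a closed smooth manifold, with normal invariant $\mathfrak{n}(h)\colon\cp^m\to G/PL$. The surgery obstruction of $h$ along $\cp^i$ is called the \textit{splitting invariant} $s_{2i}(h)$. We use the following theorem of Sullivan; see \cite[\S\S 13B, 14C]{Wa}.

\begin{thm}[Sullivan]\label{sullivan}
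The map $h$ is homotopic to a PL homeomorphism if and only if $s_{2i}(h)=0$ for all $0<i<m$. These invariants are computed as follows.
\begin{enumerate}
\item $8s_{4j}(h)$ is the signature of a transverse preimage of $\cp^{2j}$ minus the signature of $\cp^{2j}$.
\item There is a universal class $\mathcal{K}\in\prod_{i\geq0}H^{4i+2}(G/PL;\Z/2)$ such that
\[s_{4j+2}(h)=\langle V^2\cdot\mathfrak{n}(h)^*\mathcal{K},[\cp^{2j+1}]\rangle,\]
where $V$ is the total Wu class of $\cp^{2j+1}$.
\end{enumerate}
\end{thm}

\section{The dual action functional}
\subsection{Reduction to finite dimensions}
Let $L^2_0$ be the space of square integrable loops $\T\to\C^n$ of mean zero, with the action $(s\cdot v)(t)=v(t+s)$. Put $V_j=\{t\mapsto e^{2\pi jtJ}a : a\in\C^n\}$, so that $V_j\cong\C_j^n$. The operator $D=-J\frac{d}{dt}$ acts on $V_j$ by $2\pi j$. Let $\Pi$ be its inverse on $L^2_0$.

Let $G$ be the Legendre transform of $H$. Then $\nabla G=(\nabla H)^{-1}$, and $G''$ satisfies the same bounds as $H''$. Clarke's functional with parameter $\eta>0$ is
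\[\Psi_\eta(v)=\int_0^1G(v)\,dt-\frac\eta2\langle\Pi v,v\rangle .\]
It is invariant and homogeneous of degree $2$, and it has a Lipschitz gradient.

A loop $v$ is critical if and only if $z=\nabla G(v)$ differs from $\eta\Pi v$ by a constant, that is, if and only if $Dz=\eta\nabla H(z)$. Thus nonzero critical points exist only if $\eta$ is an integer $k$. They are then the positive multiples of the loops
\[v_{k,x}(t)=\nabla H(\varphi_{kt}(x)),\qquad x\in Y.\]
Put $A_x(t)=H''(\varphi_t(x))$. The second variation of $\Psi_k$ at $v_{k,x}$ is
\[Q_{k,x}(v)=\int_0^1\langle A_x(kt)^{-1}v,v\rangle\,dt-k\langle\Pi v,v\rangle .\]

Fix $\eta_0>1$, which we will take as large as needed, and choose $N$ with $2\pi(N+1)>c\eta_0$. Let $E=V_1\oplus\dots\oplus V_N$ and let $E'$ be its orthogonal complement in $L^2_0$. On $E'$ we have $\langle\Pi y,y\rangle\leq\|y\|^2/(2\pi(N+1))$. Hence, for $\eta\leq\eta_0$ and $w\in E$, the function $y\mapsto\Psi_\eta(w+y)$ on $E'$ is strongly convex. Let $y(\eta,w)$ be its minimizer and put
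\[\psi_\eta(w)=\Psi_\eta(w+y(\eta,w)),\qquad X_\eta=\{w\in S(E):\psi_\eta(w)<0\}.\]
Here $S(E)$ is the unit sphere. For comparison, put
\[R_a=\{w\in S(E):\|w\|^2<a\langle\Pi w,w\rangle\}.\]

\begin{prop}\label{morse}
There is an invariant function $f\colon X_{\eta_0}\to(0,\eta_0)$ with locally Lipschitz gradient, with compact sets $\{f\leq\eta\}$ for $\eta<\eta_0$, and with $X_\eta=\{f<\eta\}$. It has the following properties.
\begin{enumerate}
\item Its critical values are the integers $1\leq k<\eta_0$. The critical set at level $k$ is a submanifold $C_k$, equivariantly diffeomorphic to $Y_{(k)}$.
\item Near $C_k$, the function $f$ is smooth and Morse--Bott. Its negative bundle $\nu_k$ is equivariantly isomorphic to any invariant bundle of maximal negative subspaces of the forms $Q_{k,x}$.
\item The forms $Q_{1,x}$ are positive semidefinite.
\item If $c^2\eta\leq\eta_0$, then $X_\eta\subset R_{c\eta}\subset X_{c^2\eta}$.
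\end{enumerate}
\end{prop}
\begin{proof}
By strong convexity, $y(\eta,w)$ is locally Lipschitz. Writing $v=w+y(\eta,w)$, we get
\[\nabla\psi_\eta(w)=\nabla\Psi_\eta(v)\in E,\qquad\partial_\eta\psi_\eta(w)=-\tfrac12\langle\Pi v,v\rangle .\]
The second expression is negative whenever $w\neq0$ and $\psi_\eta(w)\leq0$. Also $\psi_\eta>0$ on $S(E)$ for small $\eta$. So for $w\in X_{\eta_0}$ the equation $\psi_\eta(w)=0$ has a unique solution $\eta=f(w)$. The implicit function theorem gives the stated regularity of $f$.

By homogeneity, the radial derivative of $\psi_\eta$ vanishes where $\psi_\eta$ does. Therefore $w$ is critical for $f$ if and only if $v$ is critical for $\Psi_{f(w)}$. Thus $C_k$ consists of the normalized projections to $E$ of the loops $v_{k,x}$.

We next check smoothness. The minimizer is characterized by the condition
\[\nabla G(v)-\eta\Pi v\in V_0\oplus E.\]
This space is finite-dimensional, and $\Pi$ maps $L^2_0$ continuously to $C^0$. So $\nabla G(v)$, and hence $v$, depends continuously on $(\eta,w)$ in the $C^0$--topology. The loops $v_{k,x}$ avoid $0$. Near them, the condition above is therefore a smooth equation for $y\in E'\cap C^0$.

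The linearization of this equation is Fredholm of index $0$, because multiplication by $G''(v)$ is invertible, $\Pi$ is compact, and $E'$ has finite codimension. It is injective because $Q_{k,x}$ is positive definite on $E'$. Hence $y(\eta,w)$ and $f$ are smooth near $C_k$. In particular, $x$ can be recovered smoothly from the corresponding point of $C_k$, which proves (1).

The Hessian of $\psi_k$ is identified, via projection to $E$, with the restriction of $Q_{k,x}$ to the $Q_{k,x}$--orthogonal complement of $E'$. The Hessian of $f$ is a positive multiple of its restriction to the tangent space of the sphere. Since $Q_{k,x}$ is positive on $E'$ and the radial direction lies in the kernel, the statement about negative bundles follows. The kernel of $Q_{k,x}$ consists of the loops $A_x(kt)\zeta(t)$, where $\zeta$ is a periodic solution of $D\zeta=kA_x(kt)\zeta$. It has dimension $2n=\dim C_k+1$. This proves (2).

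The function $f$ attains its minimum, necessarily at a critical point. So $C_1$ consists of minima, which gives (3).

For (4), recall that $\frac1{2c}|v|^2\leq G(v)\leq\frac c2|v|^2$. If $w\in R_{c\eta}$, then $\psi_{c^2\eta}(w)\leq\Psi_{c^2\eta}(w)<0$. If $w\in X_\eta$ and $y=y(\eta,w)$, then
\[\|w\|^2+\|y\|^2<c\eta\,(\langle\Pi w,w\rangle+\langle\Pi y,y\rangle).\]
Since $c\eta\langle\Pi y,y\rangle\leq\|y\|^2$, we get $w\in R_{c\eta}$.
\end{proof}

\subsection{The negative bundles}\label{negative}
We complexify $\C^n$ as a real vector space and write $i$ for the new imaginary unit. On $\mathbb{V}=\C^n\otimes_\R\C$, the operator $\sigma=-iJ$ is a Hermitian involution. For $\theta\in\R$, put $D_\theta=D+2\pi\theta\sigma$, so that
\[D(e^{2\pi i\theta t}y)=e^{2\pi i\theta t}D_\theta y.\]
For $\theta\notin\Z$, this is an isomorphism $H^1(\T;\mathbb{V})\to L^2(\T;\mathbb{V})$. Consider the Hermitian forms
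\[q_{\theta,x}(y)=\int_0^1\langle A_x^{-1}D_\theta y,D_\theta y\rangle-\langle D_\theta y,y\rangle\,dt\qquad\text{on }H^1(\T;\mathbb{V}).\]
Each is a compact perturbation of a positive definite form, and so has finite index. The family is invariant under the action $s\cdot(x,y)=(\varphi_s(x),y(\cdot+s))$.

For $0<\theta<1$, an element $y$ of the kernel satisfies $D_\theta y=A_xy$. Then $e^{2\pi i\theta t}y$ solves the linearized equation
\begin{equation}\label{lin}
D\zeta=A_x\zeta .
\end{equation}
All solutions of (\ref{lin}) are $1$--periodic, because $\varphi_1=\id$. So $y=0$. The negative spectral subspaces therefore form a vector bundle over $B\times(0,1)$. Its restrictions to the slices $B\times\{\theta\}$ are all isomorphic to one complex vector bundle $\kappa$ over $B$.

For $\theta=0$, we have $q_{0,x}(y)=Q_{1,x}(Dy)\geq0$. An element of the kernel is characterized by $A_x^{-1}Dy-y$ being constant. Thus
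\begin{equation}\label{kernel}
\ker q_{0,x}=\{a+\zeta : a\in\mathbb{V}\text{ constant},\ \zeta\text{ a solution of (\ref{lin})}\},
\end{equation}
and the decomposition $a+\zeta$ is unique.

\begin{prop}\label{kappa}
The bundle $\kappa$ has the following properties.
\begin{enumerate}
\item $\kappa\cong\C^n\oplus\tau$, where the real bundle underlying $\tau$ is $TB\oplus\R^2$.
\item $\kappa\cong\overline\kappa\otimes L^{-1}$.
\item Over $C_k$ there is an equivariant isomorphism
\[\nu_k\otimes\C\cong\bigoplus_{j=1}^{k-1}\kappa\otimes\C_j,\]
where $\kappa$ is pulled back along $C_k\to B$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Let $y=a+\zeta$ lie in the kernel (\ref{kernel}). Then $A_x^{-1}Dy=\zeta$, and hence
\begin{align*}
\frac1{2\pi}\frac{d}{d\theta}\Big|_{\theta=0}q_{\theta,x}(y)
&=\int_0^1 2\operatorname{Re}\langle\zeta,\sigma(a+\zeta)\rangle-\langle\sigma(a+\zeta),a+\zeta\rangle\,dt\\
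&=\langle\sigma\zeta(0),\zeta(0)\rangle-\langle\sigma a,a\rangle .
\end{align*}
In the last step we used that $\langle\sigma\zeta,\zeta\rangle$ is constant, since the linearized flow is symplectic. This form on the kernel is nondegenerate.

Split the kernel invariantly into a negative and a positive subbundle for this form. For small $\theta>0$, the form $q_{\theta,x}$ is negative on the first. It is positive on the sum of the second and the orthogonal complement of the kernel, because the mixed terms are $O(\theta)$. Hence $\kappa$ is isomorphic to the negative subbundle.

The constants with $\sigma a=a$ contribute a trivial summand $\C^n$. The solutions $\zeta$ form the complexification of the bundle $\mathcal{T}=Y\times\C^n$, on which $\T$ acts by $d\varphi_s$. They contribute a maximal negative subbundle $\tau$ for $\langle\sigma\cdot,\cdot\rangle$, of complex rank $n$. This form vanishes on purely imaginary vectors, so the real part is an isomorphism $\tau\to\mathcal{T}$. Finally, the radial field and the Hamiltonian field are invariant sections of $\mathcal{T}$, and the quotient by them is $TB$.

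(2) The antilinear map $Cy=e^{-2\pi it}\overline y$ carries $q_{\theta,x}$ to $q_{1-\theta,x}$. It satisfies $s\cdot(Cy)=e^{-2\pi is}C(s\cdot y)$.

(3) Decompose $L^2_0\otimes\C$ into the eigenspaces of the shift by $1/k$. The decomposition is orthogonal for $Q_{k,x}$. On the invariant summand, $Q_{k,x}$ is $Q_{1,x}$ after reparametrization, so it is positive semidefinite. For $0<j<k$ and $\theta=j/k$, the summand with eigenvalue $e^{2\pi i\theta}$ consists of the loops
\[v(t)=e^{2\pi ijt}(D_\theta y)(kt),\qquad y\in H^1(\T;\mathbb{V}).\]
For such a loop, $k(\Pi v)(t)=e^{2\pi ijt}y(kt)$, and so $Q_{k,x}(v)=q_{\theta,x}(y)$. The shift of $v$ by $s$ replaces $(x,y)$ by $(\varphi_{ks}(x),e^{2\pi ijs}y(\cdot+ks))$. This summand therefore contributes $\kappa\otimes\C_j$.
\end{proof}

In particular, $\nu_k$ has even rank $2n(k-1)$. For the round sphere one finds $\tau=nL^{-1}$, so that $\kappa$ is
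\[\kappa_0=\C^n\oplus nL^{-1}.\]

\section{Spectral sequences}
\subsection{Restricting to the iterates}
Put $X^k=X_{k+1/2}$, so that $X^0=\emptyset$. A prime on a $\T$--space or bundle will denote its fixed part under $\Z/3\subset\T$. Thus $(X^k)'$ consists of threefold iterated loops.

The critical manifold $C_k$ is fixed by $\Z/3$ if $3\mid k$, and contains no fixed point otherwise. For $3\mid k$, write $\nu_k=\nu_k'\oplus\mu_k$. Proposition \ref{kappa} gives
\begin{equation}\label{mu}
\mu_k\otimes\C\cong\bigoplus_{j\in S_k}\kappa\otimes\C_j,\qquad S_k=\{j : 0<j<k,\ 3\nmid j\}.
\end{equation}
All three bundles have even rank. They are equivariantly orientable, because $C_k$ is simply connected and $\T$ is connected. We orient them compatibly.

Fix an integer $\ell$ with $\ell+\frac12<\eta_0$. Let $\EE$ and $\EE'$ be the spectral sequences in $H^*_\T$ of the filtrations $X^0\subset\dots\subset X^\ell$ and $(X^0)'\subset\dots\subset(X^\ell)'$.

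\begin{thm}[Restricting to the iterates]\label{ss}
The inclusion of the fixed set induces a morphism of convergent spectral sequences $\EE\to\EE'$.
\begin{enumerate}
\item The $k$--th column of $\EE_1$ is free of rank one over $\Z[u]/(k^nu^n)$, on a Thom class $U_k$.
\item The $k$--th column of $\EE_1'$ vanishes if $3\nmid k$. If $3\mid k$, it is free of rank one over $\Z[u]/(k^nu^n)$, on a Thom class $U_k'$.
\item For $3\mid k$, the morphism sends $U_k$ to $\Eu(\mu_k)U_k'$.
\item Both spectral sequences degenerate at the first page.
\end{enumerate}
\end{thm}
\begin{proof}
We apply equivariant Morse theory \cite{Ws}. The Morse lemma is needed only near $C_k$, where $f$ is smooth, and elsewhere we use the gradient flow. It shows that $X^k$ is equivariantly homotopy equivalent to $X^{k-1}$ with the disk bundle $D(\nu_k)$ attached. Passing to fixed sets, $(X^k)'$ arises from $(X^{k-1})'$ by attaching $D(\nu_k')$ if $3\mid k$, and by attaching nothing otherwise.

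The Thom isomorphism and Lemma \ref{Yk} give (1) and (2). On the $k$--th column, the morphism is induced by the inclusion $\nu_k'\subset\nu_k'\oplus\mu_k$. Under the Thom isomorphisms, it is the Gysin map of the zero section of $\mu_k$ followed by restriction to that section. This is multiplication by $\Eu(\mu_k)$, which proves (3). Both first pages are concentrated in even total degrees, which proves (4).
\end{proof}

It follows that for each $k$ the sequence
\begin{equation}\label{ses}
0\to H^*_\T(X^k,X^{k-1})\to H^*_\T(X^k)\to H^*_\T(X^{k-1})\to0
\end{equation}
is exact, and likewise for the fixed sets.

\subsection{The abutment}
The groups in (\ref{ses}) turn out not to depend on $Y$.

\begin{prop}\label{abut}
Given $k$, let $\eta_0$ be sufficiently large. Then
\[H^*_\T(X^k)=\Z[u]\Big/\prod_{0<j\leq k}(ju)^n,\qquad
H^*_\T((X^k)')=\Z[u]\Big/\prod_{0<j\leq k,\ 3\mid j}(ju)^n .\]
The image of $U_k$ in the first ring is $\pm\prod_{0<j<k}(ju)^n$. If $3\mid k$, the image of $U_k'$ in the second ring is $\pm\prod_{0<j<k,\ 3\mid j}(ju)^n$.
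\end{prop}
\begin{proof}
Choose an integer $\ell\geq c^2(k+\frac12)$, let $\eta_0>\ell+\frac12$, and put $a=c(k+\frac12)$. By Proposition \ref{morse}(4), we have $X^k\subset R_a\subset X^\ell$.

The set $R_a$ is the negative set in $S(E)$ of an invariant quadratic form. So it retracts equivariantly onto the unit sphere of the sum of the $V_j\subset E$ with $2\pi j<a$. The Euler class of this representation is nonzero, so $\Z[u]\to H^*_\T(R_a)$ is surjective. The restriction $H^*_\T(X^\ell)\to H^*_\T(X^k)$ is surjective by (\ref{ses}), and it factors through $H^*_\T(R_a)$. Hence $\Z[u]\to H^*_\T(X^j)$ is surjective for all $j\leq k$. Let $I_j$ be its kernel, so that $I_0=\Z[u]$.

Suppose that $I_{j-1}$ is generated by a nonzero monomial $b$. By (\ref{ses}), the graded module $I_{j-1}/I_j$ is isomorphic to $\Z[u]/(j^nu^n)\cdot U_j$. The only homogeneous generators of the latter are $\pm U_j$. So $b$ corresponds to $\pm U_j$, and $I_j$ is generated by $b\,(ju)^n$. Induction on $j$ gives the statements about $X^k$.

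The same argument applies to the fixed sets, using $(X^k)'\subset R_a'\subset(X^\ell)'$. There the ideal changes only when $3\mid j$.
\end{proof}

\begin{thm}\label{euler}
If $3\mid k$, then $\Eu(\mu_k)=\pm\prod_{j\in S_k}(ju)^n$ in $\Z[u]/(k^nu^n)$.
\end{thm}
\begin{proof}
By Theorem \ref{ss}, the class $U_k$ restricts to $\Eu(\mu_k)U_k'$. By Proposition \ref{abut}, the image of this class in $H^*_\T((X^k)')$ is
\[\pm\prod_{0<j<k}(ju)^n=\pm\prod_{j\in S_k}(ju)^n\cdot\prod_{0<j<k,\ 3\mid j}(ju)^n .\]
Up to sign, this is also the image of $\prod_{j\in S_k}(ju)^n\cdot U_k'$. The relative group injects into $H^*_\T((X^k)')$ by (\ref{ses}), and it is free on $U_k'$.
\end{proof}

By Proposition \ref{morse}(2), the bundles $\nu_k$ do not depend on $\eta_0$ or $N$. So the theorem holds for all $k$ divisible by $3$ at once.

\section{Applications}
\subsection{Pontryagin classes}
Let $\Z_{(3)}$ denote the integers localized at $3$. For $k=3^r$ and $m\geq1$, put
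\[H_m(k)=\sum_{j\in S_k}j^{-m}\in\Z_{(3)}.\]

\begin{lemma}\label{harm}
We have $H_m(k)\equiv\frac k3(1+2^m)\pmod k$. In particular, $H_m(k)$ is always divisible by $k/3$, and for even $m$ it is a unit multiple of $k/3$.
\end{lemma}
\begin{proof}
Inversion permutes $(\Z/k)^\times$, so $H_m(k)$ is congruent modulo $k$ to the sum $\Sigma(k)=\sum_{j\in S_k}j^m$. We have $\Sigma(3)=1+2^m$. Modulo $3k$,
\[\Sigma(3k)=\sum_{j\in S_k}\big(j^m+(j+k)^m+(j+2k)^m\big)\equiv3\Sigma(k)+3km\sum_{j\in S_k}j^{m-1}\equiv3\Sigma(k).\]
The claim follows by induction on $r$.
\end{proof}

\begin{thm}\label{pont}
The total Pontryagin class of $B$ is $(1+e^2)^n$.
\end{thm}
\begin{proof}
Write the total Chern class of $\kappa$ as $P(e)$, where $P$ is an integer polynomial of degree less than $n$ with $P(0)=1$. The total Chern class of $\kappa_0$ is $(1-e)^n$.

\textit{Step 1: a congruence.} Let $k=3^r$. The bundle $\mu_k$ has rank $2n|S_k|$. So the top Chern class of $\mu_k\otimes\C$ is $(-1)^{n|S_k|}\Eu(\mu_k)^2$. By (\ref{mu}) and Theorem \ref{euler},
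\[\prod_{j\in S_k}c_{2n}(\kappa\otimes\C_j)=(-1)^{n|S_k|}\prod_{j\in S_k}(ju)^{2n}=\prod_{j\in S_k}(ju)^n\big((j-k)u\big)^n .\]
In the second equality we used that $j\mapsto k-j$ permutes $S_k$.

Apply the ring homomorphism $\Z[u]/(k^nu^n)\to\Z_{(3)}/(k^n)$ that sends $u$ to $1$. It sends $e$ to $k$, and hence $c_{2n}(\kappa\otimes\C_j)$ to $j^{2n}P(k/j)$. Dividing by the units $j^{2n}(1-k/j)^n$, we obtain
\begin{equation}\label{cong}
\prod_{j\in S_k}F(k/j)\equiv1\pmod{k^n},\qquad\text{where }F(t)=\frac{P(t)}{(1-t)^n}\in\Z[t]/(t^n).
\end{equation}
The polynomial $F$ does not depend on $k$.

\textit{Step 2: the first deviation has even degree.} Suppose $F\neq1$, and write
\[F(t)=1+d_mt^m+d_{m+1}t^{m+1}+\cdots,\qquad d_m\neq0,\quad 1\leq m\leq n-1.\]
The virtual bundle $\delta=\kappa-\kappa_0$ has rank $0$ and total Chern class $F(e)$. So $\ch(\delta)$ begins with a nonzero multiple of $e^m$. By Proposition \ref{kappa}(2), which visibly holds for $\kappa_0$ too, we have $\delta=\overline\delta\otimes L^{-1}$. Comparing the lowest terms of the Chern characters gives $(-1)^m=1$. Thus $m$ is even, and in particular $m\geq2$.

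\textit{Step 3: the limit.} Suppose $m\leq n-2$. Then we may reduce (\ref{cong}) modulo $k^{m+2}$. Since $2m\geq m+2$, this gives
\[d_mk^mH_m(k)+d_{m+1}k^{m+1}H_{m+1}(k)\equiv0\pmod{k^{m+2}}.\]
By Lemma \ref{harm}, the second summand is divisible by $k^{m+2}/3$, and the first is a unit multiple of $d_mk^{m+1}/3$. Hence $k=3^r$ divides $d_m$. This holds for all $r$, so $d_m=0$, a contradiction.

\textit{Step 4: conclusion.} By Proposition \ref{kappa}(1), we have $c(\tau)=c(\kappa)$, and the Pontryagin classes of $B$ are those of the real bundle underlying $\tau$. Steps 2 and 3 show that $c(\tau)=(1-e)^n$, except possibly in the top degree when $n$ is odd. So $p(B)=(1+e^2)^n$ with the same possible exception.

If $n$ is odd, orient $B$ by $e^{n-1}$. It then has signature $1$, as does $\cp^{n-1}$. The top Pontryagin class occurs in the $L$--polynomial with a nonzero coefficient. Hence the signature theorem shows that this class is standard as well.
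\end{proof}

\begin{remark}
The choice of the prime $3$ is made for Step 3. There we need $H_m(k)/k$ to stay away from zero for all even $m$, and for the prime $3$ this follows from the elementary Lemma \ref{harm}.
\end{remark}

\subsection{The half period}
The Pontryagin classes do not detect the splitting invariants $s_{4j+2}$. For these we use convexity once more.

\begin{lemma}\label{conj}
For $x\in Y$ and $0<t_0<1$, the linear map $d\varphi_{t_0}(x)-\id$ is invertible.
\end{lemma}
\begin{proof}
Suppose that $\zeta$ solves (\ref{lin}) and satisfies $\zeta(t_0)=\zeta(0)$. Define a loop $y\in H^1(\T;\mathbb{V})$ by $y=\zeta$ on $[0,t_0]$ and $y=\zeta(0)$ on $[t_0,1]$. The integrand of $q_{0,x}(y)$ vanishes identically. Since $q_{0,x}$ is semidefinite, $y$ lies in its kernel.

By (\ref{kernel}), we have $Dy=A_x\zeta_1$ for some solution $\zeta_1$ of (\ref{lin}). This solution vanishes on $[t_0,1]$, and so vanishes everywhere. Hence $A_x\zeta=Dy=0$ on $[0,t_0]$, and $\zeta=0$.
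\end{proof}

\begin{prop}\label{half}
The involution $\varphi_{1/2}$ of $Y$ is smoothly conjugate to the antipodal map of $S^{2n-1}$.
\end{prop}
\begin{proof}
The map $\Phi=\varphi_{1/2}-\id$ sends $\C^n\setminus\{0\}$ to itself, because the action is free. It is homogeneous of degree $1$, and it is a local diffeomorphism by Lemma \ref{conj}. Hence $x\mapsto\Phi(x)/|\Phi(x)|$ is a local diffeomorphism $Y\to S^{2n-1}$. Since $Y$ is closed and connected and $S^{2n-1}$ is simply connected, it is a diffeomorphism. Finally, $\Phi\circ\varphi_{1/2}=-\Phi$.
\end{proof}

\subsection{Conjugacy to the Hopf flow}
\begin{thm}\label{main}
There is a homeomorphism $g\colon Y\to S^{2n-1}$ with $g(\varphi_t(x))=e^{2\pi it}g(x)$ for all $x$ and $t$.
\end{thm}
\begin{proof}
Principal circle bundles are classified by their Euler classes. It therefore suffices to find a homeomorphism $B\to\cp^{n-1}$. Indeed, after composing with complex conjugation if necessary, it pulls back the Hopf bundle to $Y\to B$, and so it lifts to the required map $g$.

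For $n=2$, the surface $B$ is a sphere. For $n=3$, the smooth manifold $B$ is homotopy equivalent to $\cp^2$, and hence homeomorphic to it by Freedman's theorem \cite{Fr}. So let $n\geq4$. We apply Theorem \ref{sullivan} to $h\colon B\to\cp^{n-1}$.

The normal bundle of a transverse preimage of $\cp^{2j}$ is pulled back from that of $\cp^{2j}$. With its induced orientation, this preimage therefore has signature
\[\big\langle\mathcal{L}(B)\tanh(e)^{n-1-2j},[B]\big\rangle,\]
where $\mathcal{L}$ is the Hirzebruch class and $B$ is oriented by $h$. By Theorem \ref{pont}, this number is the same as for $\cp^{n-1}$. So all invariants $s_{4j}(h)$ vanish.

Now consider the circle bundle $\pi\colon\rp^{2n-1}\to\cp^{n-1}$. Its pullback along $h$ is $Y/\varphi_{1/2}\to B$. So $h$ is covered by a homotopy equivalence
\[\tilde h\colon Y/\varphi_{1/2}\to\rp^{2n-1}\]
with normal invariant $\mathfrak{n}(h)\circ\pi$. By Proposition \ref{half}, the source of $\tilde h$ is diffeomorphic to $\rp^{2n-1}$. Every self-equivalence of $\rp^{2n-1}$ is homotopic to the identity or to a reflection \cite{Ol}. Hence $\tilde h$ is homotopic to a diffeomorphism, and $\mathfrak{n}(h)\circ\pi$ is nullhomotopic.

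The map $\pi^*$ is injective in cohomology with $\Z/2$ coefficients. So $\mathfrak{n}(h)^*\mathcal{K}=0$, and all invariants $s_{4j+2}(h)$ vanish. By Theorem \ref{sullivan}, the map $h$ is homotopic to a homeomorphism.
\end{proof}

\begin{cor}\label{smooth}
For $n\leq4$, one can choose $g$ to be a diffeomorphism. For each $n$, there are only finitely many smooth conjugacy classes of characteristic flows of Zoll convex hypersurfaces in $\C^n$.
\end{cor}
\begin{proof}
As before, a diffeomorphism $B\to\cp^{n-1}$ yields a smooth conjugacy. The case $n=2$ is clear.

For $n=3$, the symplectic form of $B$ represents $\pm e$, and $\tau$ is stably the complex tangent bundle or its conjugate. Both signs are fixed by our conventions, independently of $Y$. Step 2 in the proof of Theorem \ref{pont} gives $c_1(\tau)=-3e$, as for the round sphere. So $c_1(B)$ is a positive multiple of the symplectic class. By \cite{OO}, a closed symplectic four-manifold with this property is diffeomorphic to a del Pezzo surface. Since $b_2(B)=1$, this surface is $\cp^2$.

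For $n=4$, we use Wall's theorem \cite{Wa6}. It states that a closed simply connected spin six-manifold with torsion-free homology is determined up to diffeomorphism by its cohomology ring and its first Pontryagin class. The manifold $B$ is spin, being homotopy equivalent to $\cp^3$. By Theorem \ref{pont}, it is diffeomorphic to $\cp^3$.

Finally, let $n\geq4$. Since $L_{2n-1}(\Z)=0$, the surgery exact sequence shows that the smooth structure set of $\cp^{n-1}$ injects into $[\cp^{n-1},G/O]$. The homotopy groups of $G$ are finite, and the Pontryagin classes determine a stable vector bundle over a finite complex up to finitely many possibilities. Hence only finitely many elements of the structure set have the standard Pontryagin classes. By Theorem \ref{pont}, the pair $(B,h)$ is one of them, and this pair determines the flow up to smooth conjugacy.
\end{proof}

\end{document}
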